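# A Near-Linear Space Bound for Consensus from Historyless Objects

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a logarithmic factor, how many historyless objects $n$ threads need to solve randomized wait-free or obstruction-free consensus. These objects include registers, test-and-set bits, and memory cells with read and swap. Fich, Herlihy, and Shavit proved in 1993 that $\Omega(\sqrt n)$ objects are necessary, while the best algorithm uses $n-1$. Linear lower bounds have since been found for special cases, but the general bound has not been improved. We raise it to $(n-2)/(3\log_2 n+9)$.

The proof summarizes a computation by the order of its first writes and leaves a stock of pending writers behind each of them. A potential function decides which stocks to spend. The bound persists if agreement is required only under polynomially many context switches. It also extends to objects that remember their last $\ell$ updates, where it is again tight up to a logarithmic factor.

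## 1 Introduction

We consider the amount of shared memory that $n$ asynchronous threads need to agree on a bit. If the threads may flip coins, or need to terminate only when running alone, plain registers suffice for the task [1]. Stronger instructions then add no computational power, but they may save space. Fich, Herlihy, and Shavit [8] therefore proposed to compare synchronization primitives by the number of instances needed for consensus. The proposal was developed into a hierarchy in [4].

The lower bound of [8] concerns *historyless* objects, whose value depends only on the last update applied to them. The most general such object is a cell of unbounded size that supports read and swap. The authors showed that $\Omega(\sqrt n)$ objects are necessary and conjectured a linear bound. For registers, Zhu [15] confirmed the conjecture more than twenty years later. For read and swap, the gap between $\Omega(\sqrt n)$ and $n-1$ has remained open [4, Table 1], [12, Table 1].

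The difficulty lies in the return value of a swap. Space lower bounds hide a computation by letting pending writers overwrite its traces. With registers, these writers learn nothing and can be used again as if the computation had never happened. A thread that swaps receives the very trace it erases.

We show that consensus requires $\Omega(n/\log n)$ historyless objects. The space complexity is thus $n^{1-o(1)}$, and swap saves at most a logarithmic factor over registers. We do not remove this last factor, so the conjectured bound $\Omega(n)$ itself remains open.

Our approach resembles an idea that Chini, Meyer, and Saivasan [3] use in safety verification. They discard all moves of the contributor threads except the *first writes*. This is sound because every first write can be backed by a supply of threads waiting to repeat it. We take a similar view of consensus computations, with one first write per cell. Our supplies are finite, and hiding a computation uses them up. The main new step is a rule for spending them. It compares the first writes of two computations with opposite decisions and cuts both sequences at nearly equal weight. Whichever computation we are then forced to follow, it replenishes more than we spent.

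The table lists the known bounds, with the new ones in bold.

| Objects | Upper bound | Lower bound |
|---|---|---|
| Registers | $n$ [1] | $n$ [5] |
| Swap without read | $n-1$ [12] | $n-1$ [12] |
| Historyless | $n-1$ [4] | $\boldsymbol{\Omega(n/\log n)}$, previously $\Omega(\sqrt n)$ [8] |
| Determined by the last $\ell$ updates | $\lceil n/\ell\rceil$ [4] | $\boldsymbol{\Omega(n/(\ell\log n))}$ |

Proofs that are not given in the main text appear in the appendix.

#### Related work

Covering arguments are due to Burns and Lynch [2] and valency arguments to Fischer, Lynch, and Paterson [9]. The proof in [8] combines the two and already keeps several threads poised at each written object. Gelashvili [10] obtained a linear bound for anonymous threads and registers. He introduced *reserving executions*, which keep each written register covered, and defined valency through them. Our stocked computations are a variant with several threads per cell. Zhu [15] proved that $n-1$ registers are needed without anonymity, and the exact value $n$ was found in [5].

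Closest to our result is the work of Ovens [12]. Besides treating swap without read, he proved a lower bound of $(n-2)/(3b+1)$ for read and swap over a domain of size $b$. Our bound is independent of the domain and is asymptotically stronger when $b=\omega(\log n)$. We slide a block of writes along a computation until the decision changes, a step that also occurs in [10,15,12]. Jayanti, Tan, and Toueg [11] gave linear bounds for implementing long-lived objects such as counters from historyless ones. Their method does not apply to a single instance of consensus.

The first-write summaries of [3] rest on the Copycat Lemma of Esparza, Ganty, and Majumdar [7]. That lemma fails for threads with identifiers or swaps, so we collect the pending writers directly. Exponential weights go back to Erdős and Selfridge [6], and the game in Section 3.3 resembles Spencer's tenure game [14].

## 2 Preliminaries

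We use the standard asynchronous shared memory model [8,12]. Logarithms are to base 2.

#### Programs

A *program* has $n$ threads and a set $X$ of $m\ge 1$ cells. Each cell holds a value from an arbitrary domain and has a fixed initial value. Threads may run different code and have infinitely many states. Each thread has two initial states, one for each input in $\{0,1\}$. Every state is of one of four kinds.

- In a *choice state*, the thread moves to any one of a non-empty set of successors. This models coin flips.
- In a *read state* for cell $x$, it moves to a successor determined by the content of $x$.
- In a *write state* for cell $x$ and value $a$, it atomically stores $a$ in $x$ and moves to a successor determined by the previous content. All writes are therefore swaps.
- In a *final state*, it has *decided* a value in $\{0,1\}$ and takes no more steps.

A thread in a write state for $x$ *covers* $x$. It covers no other cell, and it keeps covering $x$ until it moves.

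A *configuration* consists of the states of all threads and the contents of all cells. It is *initial* if all states and contents are initial. A *computation* is a finite sequence of steps $D_0\to\dots\to D_r$, where step $i$ leads from $D_{i-1}$ to $D_i$. A configuration is *reachable* if a computation from some initial configuration leads to it. A *context* is a maximal segment of a computation in which a single thread moves.

Let $T$ be a set of threads. In a *$T$-computation*, only members of $T$ move. The *view* $C|T$ consists of the states of $T$ and the contents of all cells in $C$. If $C|T=C'|T$, every $T$-computation from $C$ can be replayed from $C'$, and the views agree throughout.

#### Consensus

A program *solves consensus* if it has the following properties.

- *Agreement:* No reachable configuration contains two different decisions.
- *Validity:* If all inputs are $v$, no thread decides $1-v$.
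- *Solo termination:* For every reachable $C$ and every thread $p$, some $\{p\}$-computation from $C$ ends with $p$ in a final state.

Both obstruction-free and randomized wait-free algorithms satisfy solo termination [8,12].

An operation on an object is an *update* if it can change the object's value. One cell simulates a historyless object by storing the last update applied to it. Updates become swaps, other operations become reads, and responses are computed locally. Lower bounds for our programs thus hold for any combination of historyless objects.

## 3 Consensus from Read and Swap

The problem we address is the following.

> **Space Complexity of Consensus**
>
> **Given:** A number $n\ge 2$.
>
> **Question:** What is the least $m$ such that a program with $n$ threads and $m$ cells solves consensus?

By [4, Section 8], the answer is at most $n-1$. We first prove the lower bound. We then show that it needs only few context switches, and finally explain where the logarithm comes from.

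### 3.1 Lower Bound

**Theorem 1.** *If a program with $n$ threads and $m$ cells solves consensus, then*
$$n\le 3m(\lceil\log m\rceil+2)+2 .$$
*In particular, $m\ge (n-2)/(3\log n+9)$.*

Set $c=\lceil\log m\rceil+2$, so that $m\cdot 2^{-c}\le 1/4$. Towards a contradiction, fix a program that solves consensus with $n\ge 3cm+3$ threads.

We maintain two nearly identical configurations that lead to opposite decisions. For each cell, we also keep a stock of threads covering it. In each round, we spend some of these threads to overwrite a set of cells. In return, we follow one of the two deciding computations up to a write outside this set, and we refill the stock of every cell written on the way. We have no control over which computation this is, so both outcomes must be profitable.

#### First Writes

For a computation $\rho$, let $\mathit{fw}(\rho)$ be the word that lists the cells written in $\rho$ in the order of their first writes. It has no repeated letters, and we also treat such words as sets. A *team* is a set of exactly $cm+1$ threads.

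**Definition 2.** A $T$-computation $D_0\to\dots\to D_r$ is *stocked* if the following holds for every cell $x$ written in it. If step $j$ is the first write to $x$, there is a set $S_x\subseteq T$ of $c$ threads that cover $x$ in $D_{j-1}$ and perform none of the steps $j,\dots,r$.

To obtain such a computation, we run the threads one after another and stop the first $c$ that attempt to write to each cell. Appendix A gives the details.

**Lemma 3.** *For every reachable $C$ and every team $T$, there is a stocked $T$-computation from $C$ with at most $cm+1$ contexts at whose end some thread of $T$ has decided.*

For each team $T$ and each view $C|T$ of a reachable configuration, we fix one such computation together with a deciding thread. We replay the same computation from all reachable configurations with this view. Call it $\rho(C,T)$, and call the decision $\mathit{val}(C,T)$. For reachable $C$ and $C'$, we have:

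- **(V1)** If $C|T=C'|T$, then $\mathit{val}(C,T)=\mathit{val}(C',T)$.
- **(V2)** If some thread has decided $v$ in $C$, then $\mathit{val}(C,T)=v$.

The first property holds by construction and the second by agreement. Neither restricts what the team has learned earlier. This is why we can reuse threads after they have swapped.

#### Witnesses

The next definition is the invariant of the proof.

**Definition 4.** A *witness* consists of reachable configurations $C_0,C_1$, a team $T$, a set $U\supseteq T$ of at most $cm+2$ threads, a set $Y\subseteq X$, and a set of threads $H_x$ for each cell $x$. We require:

1. $\mathit{val}(C_0,T)=0$ and $\mathit{val}(C_1,T)=1$.
2. $C_0$ and $C_1$ agree on all threads outside $U$ and all cells outside $Y$.
3. Each $H_x$ is disjoint from $U$, and its threads cover $x$ in both configurations. Moreover, $|H_x|\le c$, with equality for $x\in Y$.

The *stock vector* of the witness is $h(x)=|H_x|$. Its *first-write words* are $\sigma_v=\mathit{fw}(\rho(C_v,T))$ for $v\in\{0,1\}$. A cell $x$ is *bare* if $h(x)=0$. A *block* is a set $B$ with $Y\subseteq B\subseteq X$ that contains no bare cell.

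Given a block $B$ and a set $F\subseteq X$, we define the result of spending on $B$ and refilling $F$:
$$
h_{B,F}(x)=
\begin{cases}
c & \text{if } x\in F,\\
h(x)-1 & \text{if } x\in B\setminus F,\\
h(x) & \text{otherwise.}
\end{cases}
$$
One round of the construction can now be described in terms of first writes alone.

**Lemma 5.** *For every witness and every block $B$, there are $v\in\{0,1\}$ and a prefix $F$ of $\sigma_v$ with $F\not\subseteq B$ such that $h_{B,F}$ is the stock vector of a witness.*

#### Choice of the Block

We give cell $x$ the weight $w(x)=2^{-h(x)}$. The weight $w(A)$ of a set $A$ is the sum of the weights of its cells. The *potential* of $h$ is
$$\Phi(h)=\sum_{x\in X}2^{-h(x)}.$$
Spending a thread doubles the weight of its cell, while refilling a cell reduces its weight to $2^{-c}$. The following lemma is purely combinatorial.

**Lemma 6.** *Let $h:X\to\{0,\dots,c\}$ and $Y\subseteq h^{-1}(c)$. Let $\sigma_0,\sigma_1$ be words over $X$ without repeated letters. There is a block $B$ such that, for each $v\in\{0,1\}$ and each prefix $F$ of $\sigma_v$ with $F\not\subseteq B$,*
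$$\Phi(h_{B,F})\le\Phi(h)-\tfrac14 .$$

**Example 7.** Take cells $x_1,\dots,x_5$, so that $c=5$. Let $h=(1,1,1,0,0)$, $Y=\emptyset$, $\sigma_0=x_4$, and $\sigma_1=x_1x_2x_3x_5$. The block $\{x_1,x_2,x_3\}$ guarantees that a bare cell is refilled. But the outcome $F=x_4$ leaves three other cells bare, and the potential rises.

The block $\{x_1\}$ does better. For $v=0$, the potential changes by $\frac12-\frac{31}{32}=-\frac{15}{32}$. For $v=1$, both $x_1$ and $x_2$ are refilled and no stock shrinks, so the potential falls by at least $\frac{15}{16}$.

We derive the theorem from the two lemmas and prove them afterwards.

*Proof of Theorem 1.* Choose a team $T$. Let $C_v$ be the initial configuration in which the threads of $T$ have input $v$ and all others have input $0$. The view $C_v|T$ is the same as when all inputs are $v$. By validity and (V1), we get $\mathit{val}(C_v,T)=v$. With $U=T$, $Y=\emptyset$, and all $H_x$ empty, this is a witness of potential $m$.

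Given a witness, choose $B$ by Lemma 6 and apply Lemma 5. The result is a witness whose potential is smaller by at least $1/4$. After $4m$ rounds, the potential is at most $0$. This is impossible, since all weights are positive. Hence $n\le 3cm+2$.

The second claim is immediate for $m>n$. Otherwise it follows from $c\le\log n+3$. ∎

*Proof of Lemma 5.* The set $U$ and the sets $H_x$ together contain at most $2cm+2$ threads. As $n\ge 3cm+3$, there is a team $T'$ disjoint from all of them.

For each $x\in B$, pick a thread $b_x\in H_x$. These threads are distinct because they cover different cells. Let $\beta$ be the sequence of their pending writes, in a fixed order. We write $D\beta$ for the result of executing it from a configuration $D$.

The threads $b_x$ lie outside $U$, so $\beta$ writes the same values from $C_0$ as from $C_1$. Since $Y\subseteq B$, the configurations $C_0\beta$ and $C_1\beta$ agree on all cells. They also agree on $T'$. By (V1), there is a $v\in\{0,1\}$ with
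$$\mathit{val}(C_0\beta,T')=\mathit{val}(C_1\beta,T')=1-v.$$

Write $\rho(C_v,T)$ as $D_0\to\dots\to D_r$, where $D_0=C_v$. No $b_x$ moves in this computation. Hence $E_i=D_i\beta$ is defined and reachable for all $i\in\{0,\dots,r\}$. We have $\mathit{val}(E_0,T')=1-v$. In $E_r$, a thread of $T$ has decided $v$, so (V2) gives $\mathit{val}(E_r,T')=v$. Consequently, there is an $i\in\{1,\dots,r\}$ with
$$\mathit{val}(E_{i-1},T')=1-v \quad\text{and}\quad \mathit{val}(E_i,T')=v. \tag{1}$$

The threads of $T'$ have the same states in $E_{i-1}$ and $E_i$. By (V1), these configurations must differ in some cell. Both hold the values written by $\beta$ on $B$. So step $i$ is a write, by some thread $q\in T$, to a cell $y\notin B$.

Let $F=\mathit{fw}(D_0\to\dots\to D_i)$. This is a prefix of $\sigma_v$, and $F\not\subseteq B$ because $y\in F$. For $x\in F$, let $S_x$ be the set that Definition 2 provides for $\rho(C_v,T)$. The new witness has team $T'$ and
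$$C'_{1-v}=E_{i-1},\qquad C'_v=E_i,\qquad U'=T'\cup\{q\},\qquad Y'=\{y\},$$
$$
H'_x=
\begin{cases}
S_x & \text{if } x\in F,\\
H_x\setminus\{b_x\} & \text{if } x\in B\setminus F,\\
H_x & \text{otherwise.}
\end{cases}
$$
We have $|U'|=cm+2$ and $|H'_x|=h_{B,F}(x)$. Requirement 1 of Definition 4 is Equation (1).

For Requirement 2, note that $D_{i-1}$ and $D_i$ differ only in thread $q$ and cell $y$. In particular, they agree on $B$. Each $b_x$ therefore receives the same value from its swap in both executions of $\beta$. So $E_{i-1}$ and $E_i$ also differ only in $q$ and $y$.

For Requirement 3, first let $x\in F$. The first write to $x$ is some step $j\le i$. The threads of $S_x$ cover $x$ in $D_{j-1}$ and perform no step from $j$ on. Thus they cover $x$ in both $D_{i-1}$ and $D_i$, and $q\notin S_x$. Since $S_x\subseteq T\subseteq U$, they belong neither to $T'$ nor to the threads of $\beta$. Hence they lie outside $U'$ and cover $x$ in $E_{i-1}$ and $E_i$.

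Now let $x\notin F$. The threads of $H'_x\subseteq H_x$ move neither in $\rho(C_v,T)$ nor in $\beta$, so they still cover $x$. They lie outside $U\cup T'$ and hence outside $U'$. Finally, all $H'_x$ have size at most $c$, and $|H'_y|=c$ because $y\in F$. ∎

*Proof of Lemma 6.* Suppose first that neither word contains a bare cell. Then $B=\sigma_0\cup\sigma_1\cup Y$ is a block, and the claim holds vacuously.

Otherwise, consider each of the two words that contains a bare cell, and take its prefix strictly before the first such cell. Let $\lambda$ be the least weight of these prefixes. By symmetry, we may assume that it is attained by a prefix $B_0$ of $\sigma_0$. Let $B_1$ be the longest prefix of $\sigma_1$ of weight at most $\lambda+\frac12$.

A bare cell has weight $1$. By the choice of $\lambda$, a prefix of $\sigma_1$ that contains a bare cell has weight at least $\lambda+1$. So $B_1$ contains none, and $B=B_0\cup B_1\cup Y$ is a block.

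Let $F\not\subseteq B$ be a prefix of $\sigma_v$. Since $B_v\subseteq B$ is a prefix of the same word, $F$ properly extends $B_v$. If $v=0$, then $F$ contains the bare cell that follows $B_0$, and $w(F)\ge\lambda+1$. If $v=1$, the maximality of $B_1$ gives $w(F)>\lambda+\frac12$. In both cases,
$$w(F)\ge w(B_{1-v})+\tfrac12. \tag{2}$$

Moreover, $B\setminus F\subseteq B_{1-v}\cup(Y\setminus F)$, and each cell of $Y$ has weight $2^{-c}$. Together with (2), this yields
$$
\begin{aligned}
\Phi(h_{B,F})-\Phi(h)
&=|F|\cdot 2^{-c}-w(F)+w(B\setminus F)\\
&\le \bigl(|F|+|Y\setminus F|\bigr)\cdot 2^{-c}+w(B_{1-v})-w(F)\\
&\le m\cdot 2^{-c}-\tfrac12\\
&\le -\tfrac14 .
\end{aligned}
$$
∎

### 3.2 Bounded Context Switching

Bounding the number of contexts is a common way to search for errors in concurrent programs [13]. The proof above has only $4m$ rounds, and each adds $O(m\log m)$ contexts. A program with too few cells therefore already fails under such a bound.

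**Proposition 8.** *Let $c=\lceil\log m\rceil+2$. Suppose a program with $m$ cells and $n\ge 3cm+3$ threads satisfies validity and solo termination. Then some computation from an initial configuration leads to two different decisions within*
$$(4m+1)(cm+m+1)=O(m^2\log m)$$
*contexts.*

The contexts are counted in Appendix A.

### 3.3 Limits of the Method

One might hope to remove the logarithm by choosing better blocks or stocks of unequal sizes. We show that the information in Lemma 5 is not enough for this.

The *stock game* is played by Scheduler and Opponent on vectors $h:X\to\mathbb N$, starting from $h=0$. A round has four moves.

1. Opponent announces words $\sigma_0,\sigma_1$ over $X$ without repeated letters.
2. Scheduler picks a set $B$ without bare cells.
3. Opponent picks a prefix $F\not\subseteq B$ of one of the words. If there is none, Scheduler wins.
4. The stocks on $B\setminus F$ fall by one, and Scheduler sets those on $F$ freely.

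Scheduler plays with *budget* $N$ if $\sum_x h(x)\le N$ holds after every round. By Lemma 6, she wins with budget $m(\lceil\log m\rceil+2)$. This is optimal up to a constant factor.

**Proposition 9.** *Let $m=2^k$ with $k\ge2$. Scheduler cannot force a win with budget $(k-1)m/2$.*

*Proof (Idea).* Opponent sorts the cells by their stocks and deals them alternately to the two words. Refilling a low stock in one word then drains the higher stocks in the other. This keeps at least $2^i$ stocks below $i$, for every $i$ from $1$ to $k-1$. The full proof is in Appendix A. ∎

The proposition concerns only the game. It does not provide a consensus algorithm with $o(n)$ cells.

## 4 Objects of Bounded Depth

We now replace cells by arbitrary deterministic objects. An object has *depth at most $\ell$* if its value after any sequence of $\ell$ updates is independent of the reachable value it held before. Operations may return any function of the current value. Historyless objects have depth at most $1$.

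An *$\ell$-buffer* stores the last $\ell$ values written to it and so has depth at most $\ell$. Consensus can be solved with $\lceil n/\ell\rceil$ such buffers [4, Theorem 6.3]. The same paper proves a lower bound of $\lceil (n-1)/\ell\rceil$ for buffers whose writes return nothing. Our argument needs no restriction on return values.

**Theorem 10.** *If $n$ threads solve consensus with $m\ge1$ objects of depth at most $\ell$, then*
$$n\le 3\ell m(\lceil\log m\rceil+2)+2.$$

*Proof (Idea).* We count stocks in bundles of $\ell$ threads. One bundle erases the value of an object and takes the place of a single pending swap. The potential argument is unaffected. Appendix B contains the formal proof. ∎

Hence no objects of depth at most $\ell$ improve on $\ell$-buffers by more than a logarithmic factor.

## 5 Conclusion

We have shown that consensus among $n$ threads needs $\Omega(n/\log n)$ historyless objects, regardless of their size. This improves the $\Omega(\sqrt n)$ bound of [8] and matches the known upper bound up to a factor $O(\log n)$. The proof reduces two deciding computations to their first writes and balances the pending writers spent on one against those gained from the other.

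Whether the true complexity is linear remains open. By Proposition 9, a linear lower bound would have to use more about programs than the stock game records.

#### Extension of the Model

Our results remain true if a read returns an atomic snapshot of all cells. Views already include the whole memory, so computations can be replayed as before. Beyond that, the proofs use only the fact that reads leave the memory unchanged.

For $k$-set agreement, one would have to balance $k+1$ computations, of which only one replenishes the stocks. Lemma 6 does not cover this situation, and we leave it open.

## A Proofs for Section 3

### Proof of Lemma 3

We build the computation in phases. For each cell $x$, we maintain a set $S_x$ of at most $c$ *parked* threads, initially empty. Parked threads never move again.

At most $cm$ threads are parked at any time, so each phase can pick an unparked thread $p\in T$. The current configuration is reachable. By solo termination, there is a $\{p\}$-computation from it that ends with $p$ in a final state. We execute this computation step by step. If $p$ is about to write to a cell $x$ with $|S_x|<c$, we stop before that write, add $p$ to $S_x$, and start the next phase. If this never happens, $p$ decides and the construction ends.

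Every phase but the last parks a thread. So there are at most $cm+1$ phases, and hence at most $cm+1$ contexts. A write to $x$ is executed only when $S_x$ already consists of $c$ parked threads covering $x$. The computation is therefore stocked. ∎

### Proof of Proposition 8

Put $g=cm+m+1$. Assume that no computation from an initial configuration with at most $(4m+1)g$ contexts leads to two different decisions. We repeat the proof of Theorem 1. It uses agreement only in Lemma 5, where (V2) is applied to $E_r$.

We show by induction that all $4m$ rounds can be carried out and that the witness configurations after $j$ rounds are reachable within $jg$ contexts. For $j=0$, they are initial.

Let $j<4m$. In the next round, each $E_i$ is reached from $C_v$ by a prefix of $\rho(C_v,T)$ followed by $\beta$. This adds at most $(cm+1)+m=g$ contexts. Extending the computation to $E_r$ by $\rho(E_r,T')$ gives at most $(j+2)g\le(4m+1)g$ contexts in total. By assumption, this computation does not contain two different decisions, so $\mathit{val}(E_r,T')=v$. The round thus goes through, and the new configurations are reachable within $(j+1)g$ contexts.

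After $4m$ rounds, the potential is at most $0$, a contradiction. ∎

### Proof of Proposition 9

Let $e_i(h)$ be the number of cells with $h(x)<i$. Opponent maintains
$$e_i(h)\ge 2^i\qquad\text{for } 1\le i\le k-1.$$
This holds initially. For $i=k-1$, it always follows from the budget, which allows at most $m/2$ cells to have stock $k-1$ or more.

In each round, Opponent lists the cells as $x_1,\dots,x_m$ in order of non-increasing stock. He lets $\sigma_0$ consist of the cells at even positions and $\sigma_1$ of those at odd positions, both in this order. Since $e_1(h)\ge2$, some cell lies outside Scheduler's set $B$. Let $x_j$ be the first such cell. Opponent picks the word containing $x_j$ and its prefix $F$ ending in $x_j$. This is a legal move.

Let $h'$ be the resulting vector, and let $1\le i\le k-2$. If $h(x_j)\ge i$, all cells of $F$ had stock at least $i$. No stock below $i$ is raised, so $e_i(h')\ge e_i(h)$.

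If $h(x_j)<i$, every cell with stock exactly $i$ precedes $x_j$ and hence belongs to $B$. By the invariant for $i+1$, the last $2^{i+1}$ cells of the list have stock at most $i$. Exactly $2^i$ of them belong to the word that was not picked, and these lie outside $F$. Each of them either already has stock below $i$, or has stock $i$ and is decremented. So $e_i(h')\ge 2^i$.

The invariant is preserved, and Opponent always has a legal move. ∎

## B Proofs for Section 4

### Proof of Theorem 10

We call the objects cells and the updates writes. A thread covers $x$ if its next step is an update of $x$. Let $c=\lceil\log m\rceil+2$ and assume $n\ge 3\ell cm+3$.

A team now has $\ell cm+1$ threads, and the sets $S_x$ of Definition 2 have size $\ell c$. Lemma 3 holds with $\ell c$ in place of $c$, by the same proof. We define $\rho$ and $\mathit{val}$ as before, and (V1) and (V2) remain true.

In a witness, we require $|U|\le\ell cm+2$ and $|H_x|=\ell\cdot h(x)$, where $h(x)\in\{0,\dots,c\}$ and $h(x)=c$ on $Y$. The other requirements are unchanged. The initial witness is built as in the proof of Theorem 1. Lemma 6 does not mention programs and applies as stated.

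It remains to check Lemma 5. The set $U$ and the sets $H_x$ contain at most $2\ell cm+2$ threads, so a team $T'$ disjoint from them exists. For each $x\in B$, pick $\ell$ threads from $H_x$, and let $\beta$ execute their pending updates in a fixed order. This sequence has two properties.

- The values it leaves on $B$ do not depend on the previous values, because the objects have depth at most $\ell$. Cells outside $B$ are unchanged.
- If it is executed from two configurations that agree on $B$ and on its threads, these threads end in the same states, because the objects are deterministic.

The first property gives $(C_0\beta)|T'=(C_1\beta)|T'$. We thus obtain $v$, the configurations $E_i$, and an index $i$ satisfying Equation (1) as before. The same property shows that step $i$ is an update, by some $q\in T$, of a cell $y\notin B$. By the second property, $E_{i-1}$ and $E_i$ differ only in $q$ and $y$.

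Define $F$ and the new witness as in Lemma 5, except that for $x\in B\setminus F$ we remove all $\ell$ chosen threads from $H_x$. The verification of Requirement 3 depends only on which threads move, so it is unchanged. The new stock vector is $h_{B,F}$.

The potential again starts at $m$, falls by at least $1/4$ per round, and stays positive. This contradiction proves $n\le 3\ell cm+2$. ∎
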